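\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Heisenberg tangents and Heisenberg rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
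\maketitle

\paragraph*{Abstract}
We prove a Darboux theorem for metric measure spaces. Suppose that a measure has positive and finite $(2n+2)$-dimensional densities, that its tangent spaces are Heisenberg groups $\HH^n$, and that it has $2n$ independent Alberti representations with respect to a Euclidean chart. Then it is concentrated on countably many biLipschitz images of subsets of $\HH^n$. No rate of convergence to the tangents, and no map with values in $\HH^n$, is assumed.

We also characterise Heisenberg rectifiability through blow-ups of Euclidean charts. As an application, intrinsic Lipschitz graphs of even codimension $k<N$ in $\HH^N$ with symplectic tangents are rectifiable in the sense of Pauls.

\tableofcontents

\section{Introduction}

\subsection{Tangent spaces and rectifiability}

A rectifiable metric space has a normed space as its tangent at almost every point \cite{Ki}. Bate \cite{B22} proved the converse: a set of finite $\mathcal H^m$-measure and positive lower density is $m$-rectifiable if, at almost every point, its tangents are uniformly biLipschitz to $\R^m$. In outline there are two halves. The tangents force $m$ independent Alberti representations, that is, decompositions of the measure into curves. A theorem of Bate and Li \cite{BL} then turns these into biLipschitz charts. Alberti representations are also present in every Lipschitz differentiability space \cite{B15}, and so in every complete doubling space with a Poincar\'e inequality (PI space) \cite{Ch}.

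\subsection{Carnot groups as models}

By a theorem of Le Donne \cite{LD}, unique tangents of doubling geodesic spaces are Carnot groups almost everywhere. The matching notion of rectifiability is due to Pauls \cite{Pau}. Antonelli, Le Donne and Merlo conjectured that Bate's theorem holds with a Carnot group $\mathbb G$ in place of $\R^m$ \cite[Conjecture 7.1]{ALM}. Towards this they extended the theorem of Bate and Li to Alberti representations that are independent \emph{with respect to a Lipschitz map into $\mathbb G$} \cite[Theorem 1.1]{ALM}.

The need for such a map is an obstacle with no Euclidean counterpart. Lipschitz maps into $\R^m$ are abundant, whereas a Lipschitz map into a non-Abelian group solves a nonlinear system of differential equations. To our knowledge, non-Abelian charts have so far been obtained from tangents only when these are approached at a H\"older rate. Le Donne and Young \cite{LY} treat smooth sub-Riemannian manifolds with constant nilpotentisation. Hypersurfaces of $\HH^N$, $N\ge2$, are treated in \cite{ALD} when smooth, and by Di Donato, F\"assler and Orponen \cite{DFO} when of class $C^{1,\alpha}_{\HH}$. See also the introduction of \cite{JNGV2}.

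\subsection{Main results}

We remove this obstacle for the Heisenberg groups. Throughout, $n\geq1$, $m=2n$ and $Q=m+2$. We fix a left-invariant homogeneous distance on $\HH^n$ and denote by $\pi:\HH^n\to\R^m$ the horizontal projection. The space $(X,d)$ is complete and separable, and $\mu$ is a Radon measure on it with
\begin{equation}\label{dens}
0<\liminf_{r\to0}\frac{\mu(B(x,r))}{r^Q}\le\limsup_{r\to0}\frac{\mu(B(x,r))}{r^Q}<\infty\qquad\text{for $\mu$-a.e. }x.
\end{equation}
Tangents, blow-ups and Alberti representations are recalled in Section \ref{s:prel}.

\begin{definition}
The measure $\mu$ is \emph{$\HH^n$-rectifiable} if it is concentrated on countably many biLipschitz images of compact subsets of $\HH^n$.

It has \emph{Heisenberg tangents} at $x$ if, for some $K_x$, every tangent at $x$ is isometric to $\HH^n$ with a left-invariant homogeneous distance within a factor $K_x$ of the fixed one. The distance may depend on $x$ and on the tangent.
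\end{definition}

\begin{theorem}\label{t:A}
Suppose that $\mu$ satisfies \eqref{dens} and has Heisenberg tangents almost everywhere. The following are equivalent.
\begin{itemize}
\item[(i)] $\mu$ is $\HH^n$-rectifiable.
\item[(ii)] There are countably many Borel sets $X_i$, covering almost all of $X$, and Lipschitz maps $u_i:X\to\R^{2n}$, such that $\mu\llcorner X_i$ has $2n$ $u_i$-independent Alberti representations.
\end{itemize}
In particular (i) holds if $X$ is a PI space, or any Lipschitz differentiability space, with $2n$-dimensional charts.
\end{theorem}

By \cite[Theorem 1.1]{ALM}, such a space then decomposes into Pansu differentiability spaces. Theorem \ref{t:A} follows from a criterion that is invariant under biLipschitz maps.

\begin{definition}
A Lipschitz map $u:X\to\R^m$ is \emph{$\HH^n$-flat} at $x$ if there is $K_x$ with the following property. For every blow-up $(Y,u_\infty)$ of $(X,u)$ at $x$ there are a $K_x$-biLipschitz bijection $\Phi:Y\to\HH^n$ and a matrix $A$ with $|A|,|A^{-1}|\le K_x$, such that $u_\infty=A\circ\pi\circ\Phi$.
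\end{definition}

\begin{theorem}\label{t:B}
A measure satisfying \eqref{dens} is $\HH^n$-rectifiable if and only if condition (ii) of Theorem \ref{t:A} holds with each $u_i$ being $\HH^n$-flat at almost every point of $X_i$.
\end{theorem}

These theorems do not prove the conjecture of \cite{ALM} as it is stated. They concern Heisenberg groups only, and Theorem \ref{t:B} adds two hypotheses: the Alberti representations, and the compatibility of $\Phi$ with the chart. Both are necessary for the conclusion.

It is a long-standing question whether intrinsic regular submanifolds are rectifiable in the sense of Pauls. We answer it for generic tangents in even codimension $k<N$. An $\HH$-regular submanifold $S\subset\HH^N$ of codimension $k\le N$ is locally the zero set of a $C^1_\HH$ map into $\R^k$ with surjective horizontal differential \cite{FSSC}. Call $S$ \emph{symplectic} at $x$ if the symplectic form of $\R^{2N}$ is nondegenerate on the kernel of this differential. For even $k$ this holds for an open dense set of kernels.

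\begin{theorem}\label{t:C}
Let $k<N$ be even, let $n=N-k/2$, and let $S\subset\HH^N$ be an $\HH$-regular submanifold of codimension $k$. Then $\mathcal H^Q\llcorner S$ is $\HH^n$-rectifiable if and only if $S$ is symplectic almost everywhere.
\end{theorem}

The same follows for intrinsic Lipschitz graphs of codimension $k$, since countably many such submanifolds cover them up to a null set \cite{Vi}.

\medskip

The proof starts from the $2n$ coordinates $u$ and looks for the missing one. On each ball we measure how well the contact equation $dt=\frac12\omega(u,du)$ can be solved, with $\omega$ a constant skew form. The hypotheses say only that this defect tends to zero. The main step, Theorem \ref{t:sq}, is that it is \emph{square summable} over locations and scales. This comes from a monotonicity formula. The Alberti representations lift a small vortex in $\R^{2n}$ to a flow on $X$, and the vertical flux of this flow is approximately $\omega$ times the density ratio of the measure. From one scale to the next, the mean square of the flux increases by an amount that controls the defect. The upper density bound limits the total increase.

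In Section \ref{s:darb} we glue the local solutions. Here the contact structure is essential: the infinitesimal affine symmetries of $\HH^n$ are exactly the weighted $2$-jets of functions, so they can be patched by a partition of unity. Square summability makes the accumulated distortion converge like a martingale.

Several ingredients have Euclidean models. Derivations and boundaryless currents are obtained from Alberti representations in \cite{Sc,AM}. Our numbers $\alpha$ are modelled on those of Tolsa \cite{To}. Gluing from scale to scale, with a square-summability condition for biLipschitz control, belongs to Reifenberg theory \cite{CC,DT}. Contact Hamiltonians are used as in Moser's proof of Gray's theorem \cite{Ge}. Proposition \ref{p:lin} follows the analysis of blow-ups of charts in \cite{Ch,CKS}.

\section{Preliminaries}\label{s:prel}

In this section we fix notation and state the technical theorem to which the main results reduce.

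\subsection{Heisenberg groups}

Skew forms on $\R^m$ carry the scalar product $\sum_{i<j}\omega_{ij}\omega'_{ij}$. Define $\lambda_\omega(z)\in\R^m$ by $\lambda_\omega(z)\cdot e=\frac12\omega(z,e)$. For $|\omega|=1$, let $\HH_\omega$ be $\R^m\times\R$ with
\[
(z,\tau)(z',\tau')=(z+z',\tau+\tau'+\tfrac12\omega(z,z')),\qquad \|(z,\tau)\|=\max(|z|,|\tau|^{1/2}),
\]
and $d_\omega(p,q)=\|p^{-1}q\|$. Put $U_R=\{\|p\|<R\}$, and identify $z$ with $(z,0)$. We take $\HH^n=\HH_{\omega_0}$ for a fixed nondegenerate $\omega_0$. The left-invariant fields $X_j=\partial_j+\lambda_\omega(z)_j\partial_\tau$ satisfy $[X_i,X_j]=\omega_{ij}\partial_\tau$. Write $\nabla_\omega f=(X_jf)_j$ and $\dv_\omega G=\sum X_jG_j$.

\begin{lemma}\label{l:model}
The following hold uniformly for $\omega$ in a compact set of nondegenerate unit forms.
\begin{itemize}
\item[(a)] Every $f\in C_c^\infty(U_R)$ with $\int f=0$ equals $\dv_\omega G$ for some $G\in C^\infty_c(U_R)$, depending linearly and continuously on $f$ and smoothly on $\omega$. The same holds with the right-invariant fields $X_j^R$.
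\item[(b)] If the skew form $\xi$ is orthogonal to $\omega$, then
\[
\rho^{Q+2}|\xi|^2+\rho^{-2}\inf_c\|H-c\|^2_{L^2(U_\rho)}\le C\|\nabla_\omega H-\lambda_\xi\|^2_{L^2(U_{C\rho})}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Bogovskii's formula, $f=\dv_zG'+\partial_\tau g=\dv_\omega G'+\partial_\tau(g-\lambda_\omega\cdot G')$ with $G',g\in C_c^\infty(U_R)$. Now use $\partial_\tau=\sum_{i,j}\omega_{ij}X_iX_j$.

(b) The field $\Sigma=\nabla_\omega H-\lambda_\xi$ satisfies
\begin{equation}\label{comm}
X_i\Sigma_j-X_j\Sigma_i=\omega_{ij}\partial_\tau H-\xi_{ij}.
\end{equation}
Taking the scalar product with $\xi$ and integrating against a bump function bounds $|\xi|$. Jerison's Poincar\'e inequality \cite{Je} then bounds $H-c$.
\end{proof}

\subsection{Tangents and Alberti representations}

By \eqref{dens}, the Vitali covering theorem holds for $\mu$, and measures can be differentiated with respect to $\mu$ \cite[Section 3.4]{HKST}. Call a compact set $X_0$ \emph{regular} if $\mu(B(x,r))\approx r^Q$ uniformly for $x\in X_0$ and small $r$. Regular sets are doubling, and countably many of them cover almost all of $X$.

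Let $x$ be a density point of a regular set $X_0$. A \emph{blow-up} of $(X,u)$ at $x$ is a pointed Gromov--Hausdorff limit $(Y,u_\infty)$ of $(X_0,d/r_i,x)$ together with the maps $(u-u(x))/r_i$, where $r_i\to0$. We call $Y$ a \emph{tangent}. These notions do not depend on $X_0$. The tangents are the supports of the measured tangents of $X$ at $x$, as in \cite{B22,ALM}. For doubling $\mu$ they are the usual Gromov--Hausdorff tangents.

A \emph{fragment} is a biLipschitz map from a compact subset of $\R$ into $X$. An \emph{Alberti representation} is a decomposition $\mu=\int\mu_\gamma\,d\mathbb P(\gamma)$, where $\mathbb P$ is a probability on fragments and $\mu_\gamma\ll\mathcal H^1\llcorner\operatorname{im}\gamma$. Following \cite{B15}, $m$ representations are \emph{$u$-independent} if there are closed, convex, one-sided cones $C_i\subset\R^m$ with two properties: any vectors $v_i\in C_i\setminus\{0\}$ form a basis, and $(u\circ\gamma)'\in C_i\setminus\{0\}$ almost everywhere for $\mathbb P_i$-almost every $\gamma$.

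\begin{lemma}\label{l:der}
Let $\mu$ have $m$ $u$-independent Alberti representations. There are a separable Banach space $Z\supset X$, a Lipschitz extension of $u$ to $Z$, a finite measure $\nu\gg\mu$ on $Z$, and a linear map $V=(V_1,\dots,V_m)$ from Lipschitz functions on $Z$ to $L^\infty(\nu;\R^m)$, such that:
\begin{itemize}
\item[(V1)] $|V_ig|\le\Lip(g|_A)$ almost everywhere on each Borel set $A$;
\item[(V2)] the chain rule holds for smooth functions of finitely many Lipschitz functions;
\item[(V3)] $\int Vg\,d\nu=0$.
\end{itemize}
Moreover, the matrix $a=(V_iu^j)_{ij}$ is invertible $\mu$-almost everywhere.
\end{lemma}

\begin{proof}
Embed $X$ in a separable Banach space $\mathcal B$, and let $Z=\mathcal B\times\R$ with the maximum norm. Reparametrise each fragment linearly so that it is $1$-Lipschitz, and regard its domain as a subset of a circle of length $1+2\operatorname{diam}\operatorname{Dom}\gamma$. Interpolate affinely on the complementary arcs, and add the coordinate $\dist(s,\operatorname{Dom}\gamma)$. This gives a $1$-Lipschitz loop $\hat\gamma$ that lies in $X$ exactly for $s\in\operatorname{Dom}\gamma$. With $ds$ the normalised length of the circle, set
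\[
\nu_i=\int\hat\gamma_\#(ds)\,d\mathbb P_i,\qquad \nu=\sum_i\nu_i,\qquad (V_ig)\,\nu=\int\hat\gamma_\#\big((g\circ\hat\gamma)'ds\big)\,d\mathbb P_i .
\]
Properties (V1)--(V3) hold loop by loop, and $\mu\ll\nu_i$. If $A\subset X$ and $\nu_i(A)>0$, then $\int_AV_iu\,d\nu\in C_i\setminus\{0\}$. Hence $V_iu\in C_i\setminus\{0\}$ at $\mu$-almost every point.
\end{proof}

By (V1), $V$ is local. By differentiation with respect to $\mu$, at $\mu$-almost every $x$ the ratio $\nu(B(x,r))/\mu(B(x,r))$ has a positive finite limit, and $x$ is a $\nu$-Lebesgue point of any given bounded Borel function.

\begin{theorem}\label{t:main}
Let $Z,\nu,V,u,a$ be as above. Let $E\subset Z$ be compact, let $K\ge\max(1,\Lip u)$, and let $\mathcal W=-\mathcal W$ be a compact set of nondegenerate unit forms. Assume the following, uniformly for $x\in E$.
\begin{itemize}
\item[(S1)] $K^{-1}r^Q\le\nu(B(x,r))\le Kr^Q$ for $r\le1$.
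\item[(S2)] $|a(x)^{-1}|\le K$, and $\int_{B(x,r)}|a-a(x)|^2d\nu=o(r^Q)$ as $r\to0$.
\item[(S3)] For each $r$ there are $\omega\in\mathcal W$ and a function $t$ on $E\cap B(x,r)$ such that, on this set, $\varphi=(u-u(x),t)$ satisfies
\[
K^{-1}d(y,y')-o(r)\le d_\omega(\varphi(y),\varphi(y'))\le Kd(y,y')+o(r).
\]
\end{itemize}
Then $\nu\llcorner E$ is $\HH^n$-rectifiable.
\end{theorem}

Sections \ref{s:calc}--\ref{s:darb} prove this theorem. Implicit constants there depend on $n,K,\mathcal W,\nu(Z)$ and on the parameters shown as subscripts.

\section{Calculus near a flat set}\label{s:calc}

In this section we introduce approximate solutions of the contact equation. We then prove a Poincar\'e inequality, with an error term for the holes of $E$, and use it to compare such solutions.

\subsection{Nets and square functions}

Let $d_E=\dist(\cdot,E)$ and $r_k=4^{-k}$. Let $\D_k$ consist of the balls $B=B(x_B,r_B)$, $r_B=r_k$, centred on a maximal $r_k$-separated subset of $E$, and let $\D=\bigsqcup_{k\ge0}\D_k$. By (S1), fixed dilates of the balls of $\D_k$ have bounded overlap. Choose $C/r_k$-Lipschitz functions $\chi_B\ge0$ supported in $3B$, with $\chi_B\gtrsim1$ on $B$, whose sum over $\D_k$ is at most $1$ and equals $1$ on $\{d_E\le r_k\}$. Put $\av g_B=\int\chi_Bg\,d\nu/\int\chi_B\,d\nu$.

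For $e=(e_B)_{B\in\D}$ let $\|e\|^2=\sum e_B^2r_B^Q$, and define $\|e\|_{\le k}$ by summing over $r_B\ge r_k$ only. An \emph{atom} on $B$ is a function $h$ supported in $20B$ with $|h|\le1$, $\Lip h\le1/r_B$ and $\int h\,d\nu=0$.

\begin{lemma}\label{l:atoms}
If $\|e\|<\infty$ and the $h_B$ are atoms, then $\sum_k\sum_{B\in\D_k}e_Bh_B$ converges in $L^2(\nu)$, with norm $\lesssim\|e\|$. It also converges almost everywhere on $E$.
\end{lemma}

\begin{proof}
Let $f_k$ be the inner sum and $n_k^2=\sum_{\D_k}e_B^2r_B^Q$. Cancellation of the finer function and smoothness of the coarser one give $|\int f_jf_k\,d\nu|\lesssim4^{-|j-k|}n_jn_k$. This proves the first claim. Let $f$ be the sum and $S_kg=\sum_{\D_k}\chi_B\av g_B$. For the same reasons,
\[
\Big\|S_kf-\sum_{j\le k}f_j\Big\|_{L^2(E)}\lesssim\sum_j4^{-|j-k|}n_j ,
\]
which is square summable in $k$. Finally $S_kf\to f$ almost everywhere on $E$, by (S1) and Lebesgue's theorem.
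\end{proof}

A \emph{location} is a pair $(x,r)$ with $x\in E$ and $r\in\{r_k\}$. We identify $B$ with $(x_B,r_B)$. \textbf{When working at a location we rescale it to unit size}: $d,\nu,u,V$ are replaced by $d/r$, $\nu/r^Q$, $(u-u(x))/r$, $rV$. The matrix $a$ is unchanged. We write $D_R$ for the rescaled ball of radius $R$ about $x$.

For $e\geq0$, writing $\bar r=\max(r,r_B)$ and $\underline r=\min(r,r_B)$, define
\[
e^*(x,r)^2=\sum_{B\in\D}e_B^2\Big(\frac{\underline r}{\bar r}\Big)^{1/2}\Big(\frac{r_B}{\bar r}\Big)^Q\Big(1+\frac{d(x,x_B)}{\bar r}\Big)^{-Q-1}.
\]
Clearly $e_B\le e^*(B)$, and $e^*$ takes comparable values at locations of comparable scale and position. A ball of radius $s\ge r_k$ contains $\lesssim(s/r_k)^Q$ centres of $\D_k$. It follows that the weights have bounded sum and uniformly small tails, and that
\begin{gather}
\|e^*\|\lesssim\|e\|,\qquad\|e^*\|_{\le k}\lesssim\|e\|_{\le k}+\sup e,\label{star1}\\
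\sum_{x_B\in D_R,\ r_B=\rho r}e^*(B)^2\rho^Q\lesssim_R\rho^{-1/2}e^*(x,r)^2\qquad(\rho\le1).\label{star2}
\end{gather}
Scale ratios such as $\rho$ are always powers of $4$. Now put
\[
\kappa_B^2=r_B+r_B^{-Q-1}\int_{20B}d_E\,d\nu+\sup_{h\text{ atom on }B}\Big|r_B^{-Q}\int h\,a\,d\nu\Big|^2,\qquad\alpha=\kappa^*.
\]
Then $\kappa$ is bounded and $\|\alpha\|\lesssim\|\kappa\|<\infty$. For the second term of $\kappa$ use $\sum_{20r_k\ge d_E}d_E/r_k\lesssim1$. For the third, use Lemma \ref{l:atoms}, duality and $a\in L^2(\nu)$.

At a location let $b=\av a_B$, where $B$ is a nearest ball of the same radius. For $g$ supported in $D_R$,
\begin{equation}\label{alpha}
\int_{D_R}d_E\,d\nu\lesssim_R\alpha^2,\qquad\Big|\int g\,(a-b)\,d\nu\Big|\lesssim_R\alpha\,(\sup|g|+\Lip g).
\end{equation}
Indeed, subtracting a multiple of $\chi_B$ turns $g$ into a multiple of an atom on a ball of radius comparable to $Rr$. If $Rr>1$ there is nothing to prove, because $\alpha^2\gtrsim r$. In particular $b$ changes by $O(\alpha)$ between nearby locations, and $\nu(D_R\cap\{d_E>\rho\})\lesssim_R\alpha^2/\rho$.

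\subsection{Frames}

\begin{definition}
A \emph{frame} at a location is a pair $(\omega,t)$, where $\omega$ is a unit skew form and $t:Z\to\R$ is Lipschitz with $t(x)=0$. Its \emph{map} and its \emph{error} are
\[
\varphi=(u,t):Z\to\HH_\omega,\qquad\sigma=Vt-a\,\lambda_\omega(u).
\]
\end{definition}

The function $t$ scales like the square of a length. By (V2),
\begin{equation}\label{chain}
V(f\circ\varphi)=a\,(\nabla_\omega f)\circ\varphi+(\partial_\tau f\circ\varphi)\,\sigma .
\end{equation}
\emph{Recentring} at $x'$ replaces $\varphi$ by $\varphi(x')^{-1}\varphi$ and does not change $\sigma$. \emph{Changing sign} replaces $(\omega,t)$ by $(-\omega,-t)$.

A \emph{blow-up sequence} is a sequence of locations with $\alpha_i\to0$. We pass to subsequences freely. Then $r_i\to0$, and by (S2) we have $b_i\to b$ with $b$ invertible, and $\|a-b\|_{L^2(D_R)}\to0$. Frames along such a sequence are \emph{$R$-flat} if $\Lip t_i$ is bounded, $\omega_i\to\omega\in\mathcal W$, $\|\sigma_i\|_{L^2(D_R)}\to0$, and
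\begin{equation}\label{coarse}
K^{-1}d(y,y')-o(1)\le d_\omega(\varphi_i(y),\varphi_i(y'))\le Kd(y,y')+o(1)\quad\text{on }E\cap D_{2R}.
\end{equation}

\begin{lemma}\label{l:flat}
There is a constant $L_0$ such that the following holds for every $R\ge1$ and every blow-up sequence.
\begin{itemize}
\item[(a)] Let $(\omega_i,t_i)$ satisfy \eqref{coarse}, with $\omega_i\to\omega$ and $t_i$ not necessarily Lipschitz. Fix $\rho\le1/4$, and sum over the balls of rescaled radius $\rho$:
\[
t_i^\rho=\sum\chi_B\ell_B,\qquad\ell_B=t_i(x_B)+\tfrac12\omega_i(u(x_B),u).
\]
For large $i$, on $D_R\cap\{d_E\le\rho\}$ the function $t_i^\rho$ is $L_0R$-Lipschitz and has error $O(\rho)$. Moreover, there exist $R$-flat frames with $\Lip t_i\le L_0R$.
\item[(b)] For $R$-flat frames, $\varphi_{i\#}(\nu\llcorner D_R)$ converges in $U_{R/K}$ to $\vartheta\mathcal L^{m+1}$, with a constant $\vartheta\approx1$. Write $h_i\rightharpoonup H$ if $\varphi_{i\#}(h_i\nu\llcorner D_R)\to H\vartheta\mathcal L^{m+1}$ there. If $h_i$ and $Vh_i$ are bounded in $L^2(D_R)$ and $h_i\rightharpoonup H$, then $Vh_i\rightharpoonup b\nabla_\omega H$.
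\item[(c)] Frames with bounded Lipschitz constants and $\|\sigma_i\|_{L^2(D_{3K^2R})}\to0$ are $R$-flat along a subsequence.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For neighbouring $B,B'$, the function $\ell_{B'}-\ell_B$ is $O(\rho)$-Lipschitz. Its value at $x_{B'}$ is the vertical component of $\varphi_i(x_B)^{-1}\varphi_i(x_{B'})$, which is $O(\rho^2)$. So near $B$, on $\{d_E\le\rho\}$, the function $t_i^\rho-\ell_B$ is $O(\rho^2)$ and $O(\rho)$-Lipschitz. This bounds the error, and the difference quotients at distances at most $\rho$. At larger distances use $|t_i(y)-t_i(y')|\lesssim R\,d(y,y')+o(1)$, which follows from \eqref{coarse}.

For existence, apply this with $2R$ to the functions of (S3), enlarging $L_0$, and let $\rho\to0$ slowly. Then $t_i^\rho-t_i\to0$ on $E\cap D_{2R}$, and the set $\{d_E>\rho\}$ is negligible. Extend by McShane's theorem and subtract a constant.

(b) Let $f\in C_c^\infty(U_{R/K})$. For small $\delta$ and large $i$, $f\circ\varphi_i$ vanishes on the part of $D_R\setminus D_{R-\delta}$ where $d_E\le\delta$. The rest of this shell has measure $o(1)$. Using a cutoff, (V3) gives $\int_{D_R}V(h_i\,f\circ\varphi_i)\,d\nu\to0$. Take $h_i=1$ and use \eqref{chain}. The limit measure is annihilated by the $X_j$, hence by $\partial_\tau$, so it has a constant density $\vartheta$. By (S1) and \eqref{coarse}, $\vartheta\approx1$. General $h_i$ give the last claim.

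(c) Call the given frames $(\omega'_i,t_i')$, with $\omega_i'\to\omega'$, and take $3K^2R$-flat frames $(\omega_i,t_i)$. By (b), $\varphi_i(E\cap D_{3K^2R})$ becomes dense in $U_{3KR}$. By Arzel\`a--Ascoli, $t_i'-T\circ\varphi_i\to0$ uniformly on $E\cap D_{2R}$, for a continuous $T$ with $t_i'\rightharpoonup T$. By (b), $\nabla_\omega T=\lambda_{\omega'}$. Then \eqref{comm} gives $\omega'=\omega\,\partial_\tau T$. Hence $(\omega',T)=\pm(\omega,\tau)$.
\end{proof}

Let $L=2L_0+1$. The \emph{defect} of $B\in\D$ is
\[
\eps_B=\inf\{\|\sigma\|_{L^2(D_2)}:(\omega,t)\text{ is a frame at }B,\ \Lip t\le L\}.
\]
Put $\beta=\alpha+\eps^*$. The defects are bounded, and by Lemma \ref{l:flat}(a) $\eps_B\to0$ as $\alpha(B)\to0$. Hence $\beta_i\to0$ along every blow-up sequence. For $R\geq1$, every location has a frame with
\[
\Lip t\le CR,\qquad\|\sigma\|_{L^2(D_R)}\lesssim_R\beta ,
\]
which we call an \emph{$R$-frame}. To obtain one, recentre a near minimiser for a ball of radius between $Rr$ and $4Rr$. If $Rr>1$, take $t=0$.

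\subsection{A Poincar\'e inequality and its consequences}

\begin{proposition}\label{p:poinc}
Let $\Lambda=1000K^4$.
\begin{itemize}
\item[(a)] At every location, for $R\ge1$ and $g$ Lipschitz,
\[
\inf_c\|g-c\|_{L^2(D_R)}\lesssim_R\|Vg\|_{L^2(D_{\Lambda R})}+\alpha\Lip g .
\]
\item[(b)] In Lemma \ref{l:flat}(b), assume also that $\alpha_i\Lip h_i\to0$. If $3K^2s\le R$, then
\[
\limsup_i\|h_i\|^2_{L^2(D_s)}\le\vartheta\|H\|^2_{L^2(U_{2Ks})}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
First we prove the conclusion of (b) under the additional assumption
\begin{equation}\label{equi}
\lim_{\rho\to0}\limsup_i\sum_B\inf_c\int_{16B}|h_i-c|^2d\nu=0,
\end{equation}
where $B$ runs over the balls of rescaled radius $\rho$ centred in $D_{0.9R}$. Let $h_i^\rho=\sum\chi_B\av{h_i}_B$. Then $\|h_i-h_i^\rho\|_{L^2(D_{0.8R})}$ vanishes in the same iterated limit. On $\{d_E\le\rho\}$ this follows from \eqref{equi}. The remaining set has measure $O(\alpha_i^2/\rho)$, and $|h_i|\lesssim1+\Lip h_i$ there. For fixed $\rho$ the $h^\rho_i$ are bounded and equi-Lipschitz. Hence they are uniformly asymptotic on $E$ to $H^\rho\circ\varphi_i$, with $H^\rho$ continuous, and the conclusion holds for them. Finally $H^\rho\to H$ in $L^2(U_{2Ks})$, by weak lower semicontinuity.

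For (a), a change of scale reduces us to the inequality with $D_{16}$ on the left and $D_\Lambda$ on the right. For $\delta>0$ let $P_\delta<\infty$ be the best constant, over all locations and all $g$, in
\[
\inf_c\int_{D_{16}}|g-c|^2d\nu\le P_\delta\Big(\int_{D_\Lambda}|Vg|^2d\nu+(\alpha^2+\delta)(\Lip g)^2\Big).
\]
Suppose that $P_{\delta_i}\to\infty$. Choose locations and functions $h_i$ for which the left side is $1$ and the bracket is at most $2/P_{\delta_i}$. Then $\Lip h_i\gtrsim1$, so this is a blow-up sequence. Apply the inequality, with constant $P_{\delta_i}$, at the balls of small radius $\rho$ centred in $D_{\Lambda/2}$. Summing with \eqref{star2} gives
\begin{equation}\label{equi2}
\sum_B\inf_c\int_{16B}|h_i-c|^2d\nu\lesssim\rho^{3/2}.
\end{equation}
Let $R=48K^2$, and take $2K^2R$-flat frames. Their images become dense in the connected set $U_{2KR}$. So by \eqref{coarse}, any two points of $E\cap D_{R+1}$ are joined by a $\rho$-chain in $E\cap D_{\Lambda/4}$. With \eqref{equi2}, this shows that $h_i$ is bounded in $L^2(D_R)$ after subtracting constants. The set $\{d_E>\rho\}$ is handled as above. Since $Vh_i\to0$, the weak limit is constant, and we may take it to be $0$. By the first paragraph, $\|h_i\|_{L^2(D_{16})}\to0$, a contradiction. So $P_\delta$ is bounded, which proves (a).

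Finally, (a) and \eqref{star2} imply \eqref{equi} in the situation of (b).
\end{proof}

\begin{lemma}\label{l:pair}
If $g$ is supported in $D_R$ and $\sup|g|+\Lip g\le M$, then
\[
\Big|\int g\,(a-b)\,d\nu\Big|\lesssim_R\alpha\,\big(\|g\|_{L^2}+\|Vg\|_{L^2}+M\alpha\big).
\]
\end{lemma}

\begin{proof}
Let $c_\rho=\sum\int\chi_B(g-\av g_B)(a-\av a_B)\,d\nu$, summed over the balls of rescaled radius $\rho$. Then $c_\rho\to0$ as $\rho\to0$. By \eqref{alpha}, $\int g(a-b)\,d\nu=c_1+O(\alpha\|g\|_{L^2}+M\alpha^2)$. With $B'$ running over the balls of radius $\rho/4$,
\begin{align*}
c_\rho-c_{\rho/4}={}&\sum_{B,B'}\int\chi_B\chi_{B'}\big[(g-\av g_B)(\av a_{B'}-\av a_B)+(\av g_{B'}-\av g_B)(a-\av a_{B'})\big]d\nu\\
&+O\big(M\rho\,\nu(D_{R+6}\cap\{\rho/4<d_E\le3\rho\})\big).
\end{align*}
The last terms sum over $\rho$ to $O(M\alpha^2)$. The double sum is $\lesssim\sum_B\kappa_B\inf_c\int_{16B}|g-c|\,d\nu$. By Cauchy--Schwarz, Proposition \ref{p:poinc}(a) and \eqref{star2}, this is $\lesssim\rho^{-1/4}\alpha\cdot\rho^{3/4}(\|Vg\|_{L^2}+M\alpha)$. Now sum over $\rho$.
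\end{proof}

\begin{lemma}\label{l:comp}
Let two frames at the same location have Lipschitz constants at most $M$, and errors at most $e$ in $L^2(D_{\Lambda R})$. After possibly changing the sign of one of them,
\[
|\omega-\omega'|+\inf_c\|t-t'-c\|_{L^2(D_R)}\lesssim_{R,M}e+\alpha .
\]
\end{lemma}

\begin{proof}
Arrange that $\langle\omega,\omega'\rangle\ge0$, and let $\xi=\omega-\omega'$. Since $V(t-t')=a\lambda_\xi(u)+\sigma-\sigma'$, Proposition \ref{p:poinc}(a) reduces us to bounding $\xi$. Suppose that $e_i+\alpha_i=o(|\xi_i|)$ along some sequence. Then the first frames are $1$-flat, and $(t_i-t_i'-c_i)/|\xi_i|\rightharpoonup H$ with $\nabla_\omega H=\lambda_\xi$, where $\xi=\lim\xi_i/|\xi_i|$. By \eqref{comm}, $\xi=\pm\omega$. But $\langle\xi_i,\omega_i\rangle/|\xi_i|=|\xi_i|/2\le1/\sqrt2$, a contradiction.
\end{proof}

\section{Bounded density implies square-summable defects}\label{s:sq}

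The goal of this section is the following estimate.

\begin{theorem}\label{t:sq}
We have $\|\eps\|<\infty$, and hence $\|\beta\|<\infty$.
\end{theorem}

We define a flux at each scale and show that its mean square is almost monotone (Proposition \ref{p:mono}). We then show that the increments control the defects (Proposition \ref{p:def}). It is essential that all errors in the monotonicity formula are $O(\alpha\beta)$, and not merely $O(\beta^2)$.

\subsection{The flux}

Fix a large constant $R$, and choose a $2\Lambda R$-frame at each $B\in\D$. Call $B$ \emph{good} if $\alpha(B)\le\alpha_0$, where $\alpha_0$ is small. By Lemma \ref{l:flat}(c), at a good ball $\omega$ is uniformly nondegenerate, $b^{-1}$ is bounded, and \eqref{coarse} holds on $E\cap D_{20R}$ with $1$ in place of $o(1)$. We work at a good ball.

Since $\Lip t\lesssim R$, we have $\|\varphi\|\lesssim\sqrt R$ on $D_{10K^2}$. We also have $\|\varphi(y)\|\gtrsim R$ when $y\in D_{10R}\setminus D_{R/10}$ and $d_E(y)\le1$. Below, $p$ ranges over $U=U_{R^{2/3}}$, and test functions $f$ are supported in $U_{2R^{2/3}}$. Integrals containing a factor $f\circ\varphi$ are taken over $D_R$. By \eqref{alpha}, they change only by $O(\alpha^2)$ if $D_R$ is replaced by any set, or fixed Lipschitz cutoff, between $D_{R/10}$ and $D_{10R}$. So (V3), \eqref{alpha} and Lemma \ref{l:pair} apply to them, at a cost of $O(\alpha^2)$.

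Let $J$ be a smooth even probability density on $\R^m$, supported in the unit ball and positive near $0$. Write $J_s=s^{-m}J(\cdot/s)$ and $\psi=J*J_{1/4}*J_{1/16}*\cdots$. Then $\psi\in C_c^\infty$ and $\psi=J*\psi_{1/4}$. Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta=\frac12$ on $[1,\infty)$. Put
\[
\Psi_s(z,\tau)=\psi_s(z)\,s^{-2}\zeta'(\tau/s^2),\qquad\vartheta=\int\Psi_1\circ\varphi\,d\nu .
\]
By Lemma \ref{l:flat}(b), $\vartheta\approx1$. Write $f-\Psi_1\int f=\dv_\omega G$, and use \eqref{chain}, (V3) and \eqref{alpha}. This gives, uniformly on bounded sets of test functions,
\begin{equation}\label{haar}
\int f\circ\varphi\,d\nu=\vartheta\int f+O(\beta).
\end{equation}

For $\phi\in C^\infty_c(\R^m)$, an invertible matrix $b'$ and a function $g$, define the skew form
\[
\F_{b'}(\phi,g)=-\int\nabla\phi(u)\wedge b'^{-1}Vg\,d\nu,\qquad\text{where }(v\wedge v')_{ij}=v_iv'_j-v_jv_i'.
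\]
This is the flux through the level sets of $g$ of the lifted vortices with stream function $\phi$. Let $\mathsf AM=M^T-M$. Suppose that $(g-g')\nabla\phi(u)$ vanishes near $E$ in the shell where we cut off. Since $\nabla^2\phi$ is symmetric, integration by parts gives
\begin{equation}\label{flux}
\F_{b'}(\phi,g)-\F_{b'}(\phi,g')=\int(g-g')\,\mathsf A\big(b'^{-1}(a-b')\nabla^2\phi(u)\big)\,d\nu+O(\alpha^2).
\end{equation}
The error $\sigma$ of the frame does not appear in this identity.

Let $\tau_p$ be the vertical component of $p^{-1}\varphi$, and define
\[
b_s(p)=\frac{\int\Psi_s(p^{-1}\varphi)\,a\,d\nu}{\int\Psi_s(p^{-1}\varphi)\,d\nu},\qquad
W_s(p)=\F_{b_s(p)}\big(\psi_s(\cdot-\pi p),\,\zeta(\tau_p/s^2)\big).
\]
The number $|W_s|$ is invariant under rescaling and under change of sign. We use $s\in\{1,\frac14\}$. Part (a) of the next lemma also holds for any fixed smaller $s$, once $\alpha$ is small in terms of $s$.

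\begin{lemma}\label{l:W}
\begin{itemize}
\item[(a)] In $C^2(U)$ we have $W_s=\vartheta\omega+O(\beta)$ and
\[
W_s(p)=\F_b(\psi_s(\cdot-\pi p),\zeta(t))+O(\alpha).
\]
In particular $\partial_\tau W_s=O(\alpha)$.
\item[(b)] There is a kernel $\mathcal K\in C_c^\infty(U_2)$, whose values are linear maps from matrices to skew forms, such that
\[
W_1(p)-\int J(z)W_{1/4}(pz)\,dz=\int\mathcal K(p^{-1}\varphi)[a-b]\,d\nu+O(\alpha\beta).
\]
It depends only on $(\omega,b)$, and does so smoothly. It is even in $z$, odd under $(\omega,\tau)\mapsto(-\omega,-\tau)$, and has integral zero.
\item[(c)] Let $B,B'$ be good, with $3B\cap3B'\neq\emptyset$ and $r_{B'}\in\{r_B,r_B/4\}$. Work in the units of $B$. There is a function $\mathsf H\ge0$ with $\|\mathsf H\|_{L^2(3B')}\lesssim\beta$ such that, for $y\in3B\cap3B'$ and $|z|\le1$,
\[
|W_{1/4}(\varphi(y)z)|^2-|W'_{1/4}(\varphi'(y)z)|^2=O(\alpha\mathsf H(y)).
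\]
Here primes refer to the frame of $B'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $V\tau_p=a\lambda_\omega(u-\pi p)+\sigma$. By \eqref{alpha} and \eqref{haar}, for any bounded matrix $M$,
\begin{equation}\label{mean}
\int\nabla\psi_s(u-\pi p)\wedge MV[\zeta(\tau_p/s^2)]\,d\nu=\vartheta\int_{\R^m}\nabla\psi\wedge Mb\lambda_\omega\,dz+O(\beta).
\end{equation}
The same estimates give
\begin{equation}\label{bs}
b_s(p)-b=\vartheta^{-1}\int\Psi_s(p^{-1}\varphi)(a-b)\,d\nu+O(\alpha\beta)=O(\alpha).
\end{equation}
Derivatives in $p$ only change the test functions. Since $-\int\nabla\psi\wedge\lambda_\omega=\omega$, the first claim follows. The second follows from \eqref{flux} and \eqref{alpha}.

(b) Let $\mathsf L[M]=\int\nabla\psi\wedge b^{-1}M\lambda_\omega\,dz$. Expand $b_s^{-1}$ to first order, and use \eqref{mean} and \eqref{bs}:
\[
W_s(p)=\F_b\big(\psi_s(\cdot-\pi p),\zeta(\tau_p/s^2)\big)+\int\Psi_s(p^{-1}\varphi)\,\mathsf L[a-b]\,d\nu+O(\alpha\beta).
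\]
For $s=1$, insert $\psi=J*\psi_{1/4}$ and apply \eqref{flux} to each translate of $\psi_{1/4}$. Writing $(z',\tau')=w^{-1}(z,\tau)$ for $w\in\R^m$, we obtain the claim with
\[
\mathcal K(z,\tau)[M]=\int J(w)\Big\{\big(\zeta(\tau)-\zeta(16\tau')\big)\mathsf A\big(b^{-1}M\nabla^2\psi_{1/4}(z')\big)
+\big(\Psi_1(z,\tau)-\Psi_{1/4}(z',\tau')\big)\mathsf L[M]\Big\}dw.
\]
The symmetries can be read off this formula. The second term has integral zero. So does the first, because $\int(\zeta(\tau)-\zeta(16\tau'))\,d\tau=\frac12\omega(w,z)$ is linear in $z$.

(c) Recentre both frames at $x_{B'}$. By Lemma \ref{l:comp} we may assume that $|\omega-\omega'|\lesssim\beta$, and that $h=t-t'-c$ satisfies $\|h\|_{L^2(RB')}+\|Vh\|_{L^2(RB')}\lesssim\beta$. Put $\mathsf H=\beta+|h|$, $p=\varphi(y)z$ and $p'=\varphi'(y)z$. Then $\pi p=\pi p'$. Moreover $\tau_p-\tau'_{p'}$ is $h-h(y)$ plus an affine function of $u$ with coefficients $O(\beta)$. So for smooth $f$, the function $f(p^{-1}\varphi)-f(p'^{-1}\varphi')$ and its $V$-derivative are $O(\mathsf H(y))$ in $L^2(RB')$. Cut off between $D_{R/10}$ and $D_{R/5}$. Then Lemma \ref{l:pair} gives
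\begin{equation}\label{change}
\int\big(f(p^{-1}\varphi)-f(p'^{-1}\varphi')\big)(a-b)\,d\nu=O(\alpha\mathsf H(y)).
\end{equation}
In the quotients defining $b_{1/4}(p)-b$ and $b_{1/4}'(p')-b$, the numerators are therefore $O(\alpha)$ and differ by $O(\alpha\mathsf H(y))$. The denominators differ by $O(\mathsf H(y))$. Hence $b_{1/4}(p)-b'_{1/4}(p')=O(\alpha\mathsf H(y))$.

It remains to change $\tau_p$ into $\tau'_{p'}$ in the flux. Consider points of the cutoff shell that are near $E$ and have $|u-\pi p|\le1$. There $|\tau_p|\gtrsim R^2$. Also $|\tau_p-\tau'_{p'}|\lesssim R$, because $h$ is Lipschitz and small in $L^2$, hence small on $E$. So $\zeta(16\tau_p)=\zeta(16\tau'_{p'})$ at such points, and \eqref{flux} applies. By \eqref{change} and \eqref{bs}, its right side is $O(\alpha\mathsf H(y))$.
\end{proof}

\subsection{The monotonicity formula}

At a good ball $B$, let $\overline W(p)=\int J(z)W_{1/4}(pz)\,dz$ and
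\[
\Var(p)=\int J(z)\,|W_{1/4}(pz)-\overline W(p)|^2dz,\qquad\mathsf v_B^2=\int\chi_B\,\Var\circ\,\varphi\,d\nu .
\]
At the other balls set $W=0$ and $\mathsf v_B=0$. The numbers $\mathsf v_B$ are bounded.

\begin{proposition}\label{p:mono}
Let $I_k=\sum_{B\in\D_k}\int\chi_B|W_1^B\circ\varphi_B|^2d\nu$, with $\nu$ not rescaled. Then
\[
I_{k+1}-I_k=\sum_{B\in\D_k}\Big(\mathsf v_B^2+O\big(\alpha(B)\beta(B)\big)\Big)r_B^Q .
\]
Consequently $\|\mathsf v\|_{\le k}^2\lesssim1+\|\beta\|_{\le k}$.
\end{proposition}

\begin{proof}
Rescale so that $r_k=1$. Near a ball that is not good we have $\alpha\beta\gtrsim1$, and all the terms below are bounded. So only good balls need attention.

\emph{Step 1: the increment is a variance plus a divergence.} By Lemma \ref{l:model}(a) we can write $2\vartheta\langle\omega,\mathcal K\rangle=-\sum_jX_j^R\mathsf k_j$, with $\mathsf k_j$ smooth in $(\vartheta,\omega,b)$. Average over the two symmetries in Lemma \ref{l:W}(b). Then $\mathsf k_j$ is invariant under change of sign and odd in $z$, so $\int\mathsf k_j=0$. Define $G=(G_j)$ by
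\[
G_j(p)=\int J(z)z_j\int_0^1|W_{1/4}(p\cdot sz)|^2ds\,dz+\int\mathsf k_j(p^{-1}\varphi)[a-b]\,d\nu .
\]
Set $G=0$ if the ball is not good. The divergence of the first term is $\int J(z)|W_{1/4}(pz)|^2dz-|W_{1/4}(p)|^2$. By Lemma \ref{l:W}(a),(b), the divergence of the second is $|W_1|^2-|\overline W|^2+O(\alpha\beta)$. Hence
\begin{equation}\label{local}
|W_{1/4}|^2-|W_1|^2=\Var-\dv_\omega G+O(\alpha\beta).
\end{equation}
Since $\int J(z)z\,dz=0$, Lemma \ref{l:W}(a) gives $G=O(\beta)$ in $C^2$, and $\partial_\tau G=O(\alpha)$.

For neighbouring $B,B'\in\D_k$ and $y\in3B\cap3B'$, we claim that
\begin{equation}\label{GG}
G_B(\varphi_B(y))-G_{B'}(\varphi_{B'}(y))=O(\alpha\mathsf H(y)).
\end{equation}
For the first term of $G$ this is Lemma \ref{l:W}(c). In the second term, \eqref{change} handles the change of $p^{-1}\varphi$. The parameters of $\mathsf k_j$ change by $O(\beta)$, which costs $O(\alpha\beta)$. The matrix $b$ in the bracket changes by $O(\alpha)$, which also costs $O(\alpha\beta)$, by \eqref{haar} and $\int\mathsf k_j=0$.

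\emph{Step 2: the divergence has small integral.} Let $\widetilde G_B=b_B^{-T}G_B\circ\varphi_B$. Apply (V3) to the components of $\chi_B\widetilde G_B$, and use \eqref{chain}:
\begin{align*}
-\sum_B\int\chi_B(\dv_{\omega_B}G_B)\circ\varphi_B\,d\nu
={}&\int\sum_BV\chi_B\cdot\widetilde G_B\,d\nu+\sum_B\int\chi_B\,b_B^{-1}\sigma_B\cdot(\partial_\tau G_B)\circ\varphi_B\,d\nu\\
&+\sum_{B,j}\int\chi_B\big(b_B^{-1}(a-b_B)(\nabla_{\omega_B}G_{B,j})\circ\varphi_B\big)_j\,d\nu .
\end{align*}
Each of the three terms on the right is $O(\sum_B\alpha\beta)$. For the first, use $\sum V\chi_B=0$ and \eqref{GG} on $\{d_E\le1\}$, and \eqref{alpha} elsewhere. For the second, use $\|\sigma\|_{L^2}\lesssim\beta$ and $\partial_\tau G=O(\alpha)$. For the third, use \eqref{alpha}.

\emph{Step 3.} By Lemma \ref{l:W}(c), with \eqref{alpha} for the set $\{d_E>1/4\}$,
\[
I_{k+1}=\sum_{B\in\D_k}\Big(\int\chi_B|W^B_{1/4}\circ\varphi_B|^2d\nu+O(\alpha\beta)\Big).
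\]
Integrating \eqref{local} now gives the formula. Finally $0\le I_k\lesssim\nu(Z)$, because $|W|\lesssim1$. Sum over $k$, and use Cauchy--Schwarz and $\|\alpha\|<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sq}}

\begin{proposition}\label{p:def}
For every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $B\in\D$,
\[
\eps_B\le\eta\,\eps^*(B)+C_\eta\big(\alpha(B)+\mathsf v^*(B)\big).
\]
\end{proposition}

\begin{proof}
Otherwise there is a blow-up sequence of balls whose defects $\eps_i>0$ tend to $0$ and satisfy
\[
\alpha_i+\mathsf v_i^*=o(\eps_i),\qquad\beta_i\le2\eps_i/\eta .
\]
Their frames are $R$-flat. We shall construct frames with error smaller than $\eps_i$.

\emph{Step 1: linearisation.} Let $b_i^{-1}\sigma_i/\eps_i\rightharpoonup\Sigma$, where $\Sigma\in L^2(U)$. On $U$ consider $\mathfrak m_i=\varphi_{i\#}\nu$ and $\mathfrak q_i=\varphi_{i\#}(b_i^{-1}Vt_i\,\nu)$. By \eqref{haar} and \eqref{alpha}, along a subsequence and in the sense of distributions,
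\[
\frac{\mathfrak m_i-\vartheta_i}{\eps_i}\to\mathfrak m,\qquad\frac{\mathfrak q_i-\vartheta_i\lambda_{\omega_i}}{\eps_i}\to\mathfrak q=\mathfrak m\lambda_\omega+\vartheta\Sigma .
\]
By (V3), $\nabla_z\mathfrak m_i+\partial_\tau\mathfrak q_i=O(\alpha_i)$. Hence $\nabla_z\mathfrak m+\partial_\tau\mathfrak q=0$, and $\Omega=(\partial_j\mathfrak q_l-\partial_l\mathfrak q_j)_{jl}$ does not depend on $\tau$. The flux $\F_{b_i}(\phi,\zeta(t_i))$ is the curl of $\mathfrak q_i$ in $z$, tested against $\phi(z)\zeta'(\tau)$. So for fixed $s$, Lemma \ref{l:W}(a) gives
\begin{equation}\label{Om}
\eps_i^{-1}(W_s(p)-\vartheta_i\omega_i)\to\Omega*\psi_s(\pi p)\qquad\text{locally uniformly.}
\end{equation}

\emph{Step 2: $\Omega$ is constant.} Fix $s$ and $p\in U_{5K}$. The balls of rescaled radius $s$ centred in $D_{10K^2}$ have $\mathsf v_B=o(\eps_i)$. By Chebyshev's inequality and Lemma \ref{l:flat}(b), there are such balls $B_i$, and points $y_i\in3B_i$, with
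\[
d_E(y_i)\to0,\qquad\varphi_i(y_i)\to p,\qquad\Var_{B_i}(\varphi_{B_i}(y_i))=o(\eps_i^2).
\]
The proof of Lemma \ref{l:W}(c) applies at $y_i$ to the large frame and the frame of $B_i$. Indeed, by \eqref{coarse} the integrands of both at scale $s/4$ are confined to $\frac R{10}B_i$, up to sets of measure $O_s(\alpha_i^2)$. So the two values of $W_{s/4}$ agree up to a common sign and an error $O_s(\alpha_i)$. By \eqref{Om}, $\Omega*\psi_{s/4}$ is constant near $\pi p$. As $p$ and $s$ are arbitrary, $\Omega$ equals a constant form $\vartheta\xi$ on $U_{5K}$.

The form $(\mathfrak q-\vartheta\lambda_\xi)\cdot dz-\mathfrak m\,d\tau$ is therefore closed on $U_{5K}$. So it equals $\vartheta\,dH$ for a distribution $H$. Evaluating on the $X_j$ gives $\Sigma=\nabla_\omega H+\lambda_\xi$. Given $\delta>0$, group convolution provides $H'\in C_c^\infty$ such that $\Sigma'=\Sigma-\nabla_\omega H'-\lambda_\xi$ has $\|\Sigma'\|_{L^2(U_{4K})}\le\delta$. Replace the frames by
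\[
|\omega_i+\eps_i\xi|^{-1}\big(\omega_i+\eps_i\xi,\ t_i-\eps_i(H'\circ\varphi_i-H'(0))\big).
\]
They remain $R$-flat, with errors $O(\eps_i)$ in $L^2(D_R)$. By \eqref{chain}, now $b_i^{-1}\sigma_i/\eps_i\rightharpoonup\Sigma'$.

\emph{Step 3: from weak to strong smallness.} Fix a small $\rho$. Let $B$ run over the boundedly many balls of rescaled radius $\rho$ for which $3B$ meets $D_2$. Write their frames $(\omega_B,t_B)$ in the present units, so that
\[
\Lip t_B\lesssim\rho,\qquad\|\sigma_B\|^2_{L^2(RB)}\lesssim\rho^{Q+2}\beta(B)^2.
\]
With $\ell_B$ as in Lemma \ref{l:flat}(a), put $h_B=t_i-\ell_B-t_B-c_B$. Then
\[
Vh_B=\sigma_i-\sigma_B+a\,\lambda_{\omega_i-\omega_B}(u-u(x_B)).
\]
By Lemma \ref{l:comp}, we can choose the signs and the constants $c_B$ so that $h_B/\eps_i$ is bounded in $L^2(RB)$, and $(\omega_i-\omega_B)/\eps_i$ is bounded. Pass to a subsequence along which everything converges, and call the limits $H_B$ and $\xi_B$. Then $\xi_B\perp\omega$, since $\omega_i$ and $\omega_B$ are unit forms. Let $p_B=\lim\varphi_i(x_B)$. By Lemma \ref{l:flat}(b), $\nabla_\omega H_B-\lambda_{\xi_B}(z-\pi p_B)$ is $\Sigma'$ minus the weak limit of $b_i^{-1}\sigma_B/\eps_i$. After adjusting $c_B$, Lemma \ref{l:model}(b) and Proposition \ref{p:poinc}(b) give
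\begin{equation}\label{hB}
\lim_i\frac{\rho^{-2}\|h_B\|^2_{L^2(3B)}+\rho^{Q+2}|\omega_i-\omega_B|^2}{\eps_i^2}\lesssim\|\Sigma'\|^2_{L^2(p_BU_{C\rho})}+\rho^{Q+2}\lim_i\frac{\beta(B)^2}{\eps_i^2}.
\end{equation}
The constants here do not depend on $\rho$, $\delta$ or $\eta$. The sets $p_BU_{C\rho}$ lie in $U_{4K}$ and have bounded overlap.

On $N=D_2\cap\{d_E\le\rho\}$ define
\[
t'=t_i-\sum\chi_Bh_B=t_i^\rho+\sum\chi_B(t_B+c_B).
\]
The $h_B$ are equi-Lipschitz and tend to $0$ in $L^2$, so $c_B=-h_B(x_B)\to0$. Hence the last sum is $C\rho$-Lipschitz for large $i$, and $t'$ is $L$-Lipschitz if $\rho$ is small. Extend it to $Z$ and subtract $t'(x_i)$. Then $(\omega_i,t')$ competes in the definition of $\eps_i$. Its error is bounded on $D_2\setminus N$, a set of measure $O(\alpha_i^2/\rho)=o(\eps_i^2)$. On $N$ the error equals
\[
\sum\chi_B\big(\sigma_B-a\lambda_{\omega_i-\omega_B}(u-u(x_B))\big)-\sum h_BV\chi_B .
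\]
So \eqref{hB} and \eqref{star2} give $1\lesssim\delta^2+\rho^{3/2}\eta^{-2}$. This is false for small $\delta$ and $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sq}]
By Propositions \ref{p:mono} and \ref{p:def} and by \eqref{star1}, the finite numbers $x_k=\|\eps\|_{\le k}$ satisfy
\[
x_k\le C\eta\,(x_k+1)+C'_\eta(1+x_k^{1/2}).
\]
Choosing $\eta$ with $C\eta\le1/2$ shows that they are bounded.
\end{proof}

\section{Square-summable defects imply Darboux coordinates}\label{s:darb}

We now prove Theorem \ref{t:main}. First we compose the frames with affine maps so that they almost agree on overlaps. Then we show that these affine maps do not degenerate.

By Theorem \ref{t:sq}, $\beta(x,r_k)\to0$ for almost every $x\in E$. By Egorov's theorem, it suffices to treat a compact $E'\subset E$ on which the convergence is uniform. We shall choose a large $\Gamma\ge10$, then a small ratio $\rho\le1/\Gamma$, and then a small scale $s_0$. Cutting $E'$ into pieces, we assume that $\operatorname{diam}E'<s_0$.

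Let $s_j=\rho^js_0$. Let $\E_j$ and $\chi_B$ be nets and partitions of unity as before, built on $E'$ at the scales $s_j$. Thus $\E_0$ is a single ball. We use the norm $\|\cdot\|$ and Lemma \ref{l:atoms} for these nets. The numbers $\beta_B=\beta(x_B,r_B)$ still satisfy $\|\beta\|<\infty$. Below, $o(1)$ denotes quantities that tend to $0$ with the scale, uniformly in the position.

\subsection{Gluing the frames}

Let $\mathcal G$ be the Lie group of affine maps of $\R^{m+1}$ generated by the left translations and the graded automorphisms of $\HH^n$. Let $\theta=d\tau-\lambda_{\omega_0}\cdot dz$. Each $S\in\mathcal G$ satisfies $S^*\theta=c_S\theta$ for a constant $c_S$. View the Lie algebra of $\mathcal G$ as a space of vector fields $Y$. Then $Y\mapsto\theta(Y)$ is a linear isomorphism onto
\[
\mathcal P=\operatorname{span}\{1,\ z_i,\ z_iz_j,\ \tau\}.
\]
The four types of monomials come from vertical translations, horizontal translations, symplectic maps and dilations. We use this isomorphism to write $\exp:\mathcal P\to\mathcal G$. Then $S\exp(P)S^{-1}=\exp(S_*P)$, where $S_*h=c_S\,h\circ S^{-1}$.

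Every smooth function $h$ has a unique Taylor polynomial $\mathsf T_ph\in\mathcal P$ with $h-\mathsf T_ph=O(d(\cdot,p)^3)$. By uniqueness, $\mathsf T_{Sp}S_*h=S_*\mathsf T_ph$.

At each $B\in\E_j$ take the map of a $10\Lambda\Gamma$-frame, in the units of $B$. Compose it with a graded isomorphism $\HH_{\omega_B}\to\HH^n$ that is bounded together with its inverse, and call the result $\Phi_B$. By Lemma \ref{l:flat}(c), there is $K_1$, independent of $\Gamma$ and $\rho$, such that
\begin{equation}\label{coarse2}
K_1^{-1}\frac{d(y,y')}{r_B}-o(1)\le d(\Phi_B(y),\Phi_B(y'))\le K_1\frac{d(y,y')}{r_B}+o(1)\quad\text{on }E\cap3\Gamma B.
\end{equation}

Call $B,B'$ \emph{related} if they belong to equal or consecutive generations and $d(x_B,x_{B'})\le\Gamma\max(r_B,r_{B'})$. Write $B\sim B'$ if, in addition, $r_B=r_{B'}$. Two uniformly nondegenerate forms at distance $O(\beta)$ are equivalent under a matrix $I+O(\beta)$. So for related balls, Lemma \ref{l:comp} gives $S_{BB'}=S_{B'B}^{-1}\in\mathcal G$ with
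\begin{equation}\label{trans}
\Phi_B=S_{BB'}\Phi_{B'}+O_\rho(\beta_B).
\end{equation}
The error is measured in the Euclidean norm, in $L^2$ mean on the $3\Gamma$-fold dilate of the smaller ball. The maps are Lipschitz, so the error is also uniformly $o(1)$ at the points of $E$ in the $2\Gamma$-fold dilate.

By Lemma \ref{l:flat}(b), an affine function of $\Phi_B$ that is $O(\beta)$ in $L^2(B)$ has coefficients $O(\beta)$. Hence, for the triples used below,
\begin{equation}\label{cocycle}
S_{BB'}S_{B'B''}=S_{BB''}+O_\rho(\beta_B).
\end{equation}
For $B\sim B'$, the maps $S_{BB'}$ lie in a compact set independent of $\rho$. Their biLipschitz constants are independent of $\Gamma$ as well. We take $S_{BB}=\mathrm{id}$.

\begin{proposition}\label{p:glue}
There are maps $T_B\in\mathcal G$ and polynomials $P_{BB'}\in\mathcal P$ with
\[
T_B^{-1}T_{B'}S_{B'B}=\exp P_{BB'}\qquad(B\sim B'),
\]
such that $e_B=\max_{B'\sim B}|P_{BB'}|$ satisfies $\|e\|<\infty$ and $e_B=o(1)$. If $s_0$ is small, then $\sup e$ is as small as we wish. Moreover, each $A\in\E_{j+1}$ has a parent $B\in\E_j$ with $d(x_A,x_B)\le s_j$ and $T_B^{-1}T_A=S_{BA}+O_\rho(e_B)$.
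\end{proposition}

\begin{proof}
Take $T_B=\mathrm{id}$ on $\E_0$. Suppose that the $T_B$ are defined on $\E_j$, with small $e_B$. Fix $0\le\eta\in C^\infty_c(U_{4K_1})$ equal to $1$ on $U_{3K_1}$. By \eqref{coarse2} we can choose $\Gamma$ so large that $\eta\circ S_{B'B}$ vanishes on $U_{3K_1}$ whenever $d(x_B,x_{B'})>\Gamma s_j/2$. On $U_{3K_1}$ put
\[
h_B=\frac{\sum_{B'\sim B}(\eta\circ S_{B'B})\,P_{BB'}}{\sum_{B'\sim B}\eta\circ S_{B'B}},\qquad\text{so that }\|h_B\|_{C^3}\lesssim e_B .
\]
For $A\in\E_{j+1}$, choose a parent $B$ and define
\[
T_A=T_B\exp(\mathsf T_ph_B)\,S_{BA},\qquad p=\Phi_B(x_A).
\]

Let $A_1\sim A_2$ have parents $B_1,B_2$, so that $d(x_{B_1},x_{B_2})\le3s_j$. Write $e=e_{B_1}$ and $S=S_{B_1B_2}$, and let $\equiv$ denote equality up to $O_\rho(e^2+\beta_{B_1})$. Every $B'$ that contributes to $h_{B_1}$ or $h_{B_2}$ is related to both parents. For such $B'$, \eqref{cocycle} gives
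\[
S\exp(P_{B_2B'})S^{-1}\equiv\exp(-P_{B_1B_2})\exp(P_{B_1B'}).
\]
Thus $S_*P_{B_2B'}\equiv P_{B_1B'}-P_{B_1B_2}$. By \eqref{cocycle} again, the weights defining the two functions correspond under $S$, up to the same error. Therefore
\[
S_*h_{B_2}\equiv h_{B_1}-P_{B_1B_2}\qquad\text{in $C^2$ near }p_2=S\Phi_{B_2}(x_{A_2}).
\]
Taking Taylor polynomials, we obtain
\[
T_{B_1}^{-1}T_{A_2}\equiv\exp(P_{B_1B_2})\exp(\mathsf T_{p_2}S_*h_{B_2})\,S_{B_1A_2}\equiv\exp(\mathsf T_{p_2}h_{B_1})\,S_{B_1A_2}.
\]
With $p_1=\Phi_{B_1}(x_{A_1})$, it follows that
\[
P_{A_1A_2}\equiv(S_{A_1B_1})_*\big(\mathsf T_{p_2}h_{B_1}-\mathsf T_{p_1}h_{B_1}\big).
\]
By \eqref{coarse2} and \eqref{trans}, $d(p_1,p_2)\lesssim\rho$. So the difference of the two Taylor polynomials is $O(e\rho^3)$ on $p_1U_{C\rho}$. The map $S_{B_1A_1}$ sends $U_1$ into this set, and it multiplies $\theta$ by a constant of size $\approx\rho^2$. Hence
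\[
e_{A_1}\le C\rho\,e_{B_1}+C_\rho\big(e_{B_1}^2+\beta_{B_1}\big),
\]
with $C$ independent of $\rho$.

Choose $\rho$ small, and then $s_0$ small. By induction, the $e_B$ stay so small that $e_A\le2C\rho\,e_B+C_\rho\beta_B$. This gives the uniform bounds. Each ball has $\lesssim\rho^{-Q}$ children, so it also gives $\|e\|\lesssim_\rho\|\beta\|$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

From now on, constants may depend on $\rho$, and we return to the original units. Let $f_B=T_B\Phi_B$. Its horizontal part has the form
\[
v_B=\pi\circ f_B=M_Bu+\text{const},\qquad M_B\in GL(m,\R).
\]
Put $\tilde e_B=\beta_B+\max_{B'\sim B}e_{B'}$. Let $B'$ belong to the generation of $B$ or to the next one, with $d(x_B,x_{B'})\le8r_B$. Then $T_B^{-1}T_{B'}=S_{BB'}+O(\tilde e_B)$. The horizontal part of the error in \eqref{trans} is an affine function of $u$, so its coefficients are $O(\beta_B)$. Hence
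\begin{equation}\label{vv}
M_B^{-1}M_{B'}=I+O(\tilde e_B),\qquad|M_B^{-1}(v_{B'}-v_B)|\lesssim\tilde e_Br_B\quad\text{on }10B.
\end{equation}
If $d_{E'}(y)\le3s_j$, let $B_j(y)\in\E_j$ be a ball with nearest centre, chosen in a Borel way.

\begin{proposition}\label{p:bdd}
For almost every $x\in E'$, the matrices $M_{B_j(x)}$ and their inverses are bounded in $j$.
\end{proposition}

\begin{proof}
Let $v(y)=v_{B_j(y)}(y)$ for the last $j$ such that $B_j(y)$ is defined. On $E'$, let $v$ be the limit of these values. By \eqref{vv} the limit exists, and for $B\in\E_j$ and $y\in3B$,
\begin{equation}\label{vB}
|M_B^{-1}(v-v_B)(y)|\lesssim r_B\Big(\tilde e_B+\sum_{i\ge0}(2\rho)^i\tilde e_{B_{j+i}(y)}\Big).
\end{equation}
Let $\hat e_B$ be the mean of the bracket over $3B$. These numbers are uniformly small, and $\|\hat e\|<\infty$ by Cauchy--Schwarz.

Define the weak derivative $F(g)=-\int v\otimes Vg\,d\nu$, and put $F_B=F(\chi_B)/\int\chi_B\,d\nu$. Let $g$ be bounded, $O(1/r_B)$-Lipschitz and supported in $3B$. By (V3), \eqref{vB} and \eqref{alpha},
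\begin{equation}\label{Fg}
M_B^{-1}F(g)=\int g\,a^Td\nu-\int M_B^{-1}(v-v_B)\otimes Vg\,d\nu=b_B^T\int g\,d\nu+O(\hat e_Br_B^Q).
\end{equation}
In particular $F_B=M_B(b_B^T+O(\hat e_B))$. Let $\mathsf f(M)$ be either $\log|M|$, with the Hilbert--Schmidt norm, or $\log|\det M|$. It suffices to show that $\mathsf f_j=\sum_{\E_j}\chi_B\,\mathsf f(F_B)$ converges almost everywhere on $E'$.

Let $B\in\E_j$ and $B'\in\E_{j+1}$ satisfy $\chi_B\chi_{B'}\not\equiv0$. Put $\hat e=\hat e_B+\hat e_{B'}$, $w=\int\chi_B\chi_{B'}\,d\nu$ and
\[
\Delta_{BB'}=F_B^{-1}F(\chi_B\chi_{B'})-wI,\qquad\Delta'_{BB'}=F_{B'}^{-1}F(\chi_B\chi_{B'})-wI.
\]
By \eqref{Fg}, both are $O(\hat er_B^Q)$. Also $F_{B'}=F_B(I+N)$ with $N=O(\hat e)$. It follows that $\Delta_{BB'}-\Delta'_{BB'}=wN+O(\hat e^2r_B^Q)$.

Let $\mathsf l_B$ be the differential at $0$ of $N\mapsto\mathsf f(F_B(I+N))$. The first two derivatives of this function near $0$ are bounded, independently of $F_B$. Hence $\mathsf l_{B'}=\mathsf l_B+O(\hat e)$, and
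\[
w\,\big(\mathsf f(F_{B'})-\mathsf f(F_B)\big)=\mathsf l_B(\Delta_{BB'})-\mathsf l_{B'}(\Delta'_{BB'})+q_{BB'},\qquad q_{BB'}=O(\hat e^2r_B^Q).
\]
With $\bar\chi=\chi/\int\chi\,d\nu$, this means that
\[
\chi_B\chi_{B'}\big(\mathsf f(F_{B'})-\mathsf f(F_B)\big)=O(\hat e)\,h_{BB'}+\big(\mathsf l_B(\Delta_{BB'})+q_{BB'}\big)\bar\chi_B-\mathsf l_{B'}(\Delta'_{BB'})\,\bar\chi_{B'},
\]
where $h_{BB'}$ is an atom on $B$. On $E'$, the left sides add up to $\mathsf f_{j+1}-\mathsf f_j$. We treat the terms on the right in turn.

The series of atoms converges almost everywhere, by Lemma \ref{l:atoms}. The terms with $q_{BB'}$ are summable in $L^1$. The last terms cancel: $\sum_B\chi_B=1$ on $3B'$, so $\sum_B\Delta'_{BB'}=0$.

Finally, $\sum_{B'}\Delta_{BB'}=I\int g\,d\nu-F_B^{-1}F(g)$ with $g=\chi_B(1-\sum_{B'}\chi_{B'})$. By (V1) and the first equality in \eqref{Fg}, this is $O(\nu(3B\cap\{d_{E'}>s_{j+1}\}))$. These quantities are summable, because the sets $\{s_{j+1}<d_{E'}\le3s_j\}$ have bounded overlap.
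\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $E_l$ be the set of $x\in E'$ with $|M_{B_j(x)}^{\pm1}|\le l$ for all $j$. By Proposition \ref{p:bdd}, these sets exhaust almost all of $E'$. For $x\in E_l$, the map $T_{B_j(x)}$ multiplies distances in $\HH^n$ by factors $\approx_ls_j$. By Proposition \ref{p:glue} and the uniform form of \eqref{trans},
\[
d\big(f_{B_{j+1}(x)}(x),f_{B_j(x)}(x)\big)=o(s_j).
\]
So $f(x)=\lim_jf_{B_j(x)}(x)$ exists, and it is within $o(s_j)$ of $f_{B_j(x)}(x)$.

Let $x,y\in E_l$ with $s_{j+1}<d(x,y)\le s_j$, and let $B=B_j(x)$. In the same way, $f(y)$ is within $o(s_j)$ of $f_B(y)$. By \eqref{coarse2}, $d(f(x),f(y))\approx_ld(x,y)$ once $j$ is large. Thus $f$ is biLipschitz on all sufficiently small subsets of $E_l$, and it extends to their closures.
\end{proof}

\section{Equivalent criteria for $\HH^n$-rectifiability}

In this section we deduce Theorems \ref{t:B} and \ref{t:A}, in this order.

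\begin{proof}[Proof of Theorem \ref{t:B}]
Let $f:A\to X$ be biLipschitz, with $A\subset\HH^n$ compact. Let $u$ be a Lipschitz extension of $\pi\circ f^{-1}$. By \eqref{dens}, $\mu\ll\mathcal H^Q$. So the images of the integral lines of $X_1,\dots,X_m$ give $u$-independent representations of $\mu\llcorner f(A)$. At almost every point of $f(A)$, the blow-ups of $f^{-1}$ are biLipschitz bijections onto $\HH^n$. So $u$ is $\HH^n$-flat there. This proves necessity.

For the converse, replace $\mu$ by $\mu\llcorner X_i$ and apply Lemma \ref{l:der}. Let $X_0$ be regular, and let $u$ be $\HH^n$-flat at a density point $x$ of $X_0$. Given a blow-up with $u_\infty=A\circ\pi\circ\Phi$, choose $c>0$ and a unit form $\omega$ with $A^*\omega=c\,\omega_0$. Then $(u_\infty,c\,\tau\circ\Phi):Y\to\HH_\omega$ is biLipschitz. Its constant and the nondegeneracy of $\omega$ are controlled by $K_x$. By compactness, (S3) holds at $x$ on $X_0\cap\bar B(x,r)$, with $K$ and $\mathcal W$ depending on $x$.

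For fixed $K$, $\mathcal W$ and $r=r_k$, the least additive error in (S3) is upper semicontinuous in $x$. So Egorov's theorem covers almost all of $X_0$ by countably many compact sets satisfying (S1)--(S3). Now apply Theorem \ref{t:main}, and recall that $\mu\ll\nu$.
\end{proof}

\begin{proposition}\label{p:lin}
Let $\mu$ satisfy \eqref{dens} and have Heisenberg tangents almost everywhere. If $\mu$ has $m$ $u$-independent Alberti representations, then $u$ is $\HH^n$-flat almost everywhere.
\end{proposition}

\begin{proof}
We use Lemma \ref{l:der}. By (V2) and (V3), if equi-Lipschitz functions converge pointwise, then their $V$-derivatives converge weakly$^*$. Let $\mathcal C$ be a countable family of $1$-Lipschitz functions on $Z$, dense for pointwise convergence. For $c\in\R^m$ put $\mathsf n(\cdot,c)=\sup_{g\in\mathcal C}c\cdot Vg$. Then $c\cdot Vg\le\mathsf n(\cdot,c)\Lip(g|_A)$ almost everywhere on $A$, for every $g$ and every Borel set $A$.

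Let $x$ be a typical point. We may assume that $a(x)$ is invertible, and that $x$ is a $\nu$-Lebesgue point of $a$, of every $Vg$ with $g\in\mathcal C$, and of every $\mathsf n(\cdot,c)$. Consider a blow-up $(Y,u_\infty)$ at $x$, with $Y=(\HH^n,d')$ and base point $0$. A limit $\nu_\infty$ of the rescalings of $\nu$ is Ahlfors regular, hence comparable to Lebesgue measure.

\emph{Step 1: the limit derivations.} Each Lipschitz function $g$ on $Y$ is a limit of equi-Lipschitz functions $g_i$ on the rescaled spaces. By integration by parts, a weak limit $V^\infty g$ of $Vg_i$ does not depend on the choice of the $g_i$. By separability, one subsequence works for all $g$. The operator $V^\infty$ is linear and weakly$^*$ continuous in the above sense. It satisfies (V3) for compactly supported $g$, and $c\cdot V^\infty g\le\mathsf n(x,c)\Lip(g|_O)$ on open sets $O$.

Let $M=V^\infty\pi$ and $\nabla=\nabla_{\omega_0}$. For smooth $g$, the function $g-\nabla g(p)\cdot\pi$ has small Lipschitz constant near $p$. Hence $V^\infty g=M\nabla g$. By mollification, this extends to Lipschitz $g$.

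\emph{Step 2: the differential of $u_\infty$ is an isometry.} Let $\|z\|'=d'(0,(z,0))$. We have $d'(0,(z,\tau/k))=d'(0,(z,\tau)^k)/k\le d'(0,(z,\tau))$. Letting $k\to\infty$ shows that $\|\cdot\|'$ is a norm for which $\pi$ is $1$-Lipschitz. Thus $\|M^Tc\|'\le\mathsf n(x,c)$. On the other hand, a blow-up $g_\infty$ of $g\in\mathcal C$ is $1$-Lipschitz, and
\[
c\cdot Vg(x)=M^Tc\cdot\nabla g_\infty\le\|M^Tc\|'.
\]
So $\|M^Tc\|'=\mathsf n(x,c)$ almost everywhere.

The horizontal differential $Du_\infty$ sends $M^Tc$ to $a(x)^Tc$. At almost every point it is therefore a linear isometry between two fixed normed spaces. Let $A$ be one such isometry. Give $\HH^n$ the sub-Riemannian metric defined by the John ellipsoid of $\|\cdot\|'$. Then $A^{-1}Du_\infty$ is orthogonal. So for a unit vector $e$, the function $w=\langle A^{-1}u_\infty,e\rangle$ has unit gradient. This gradient is $M^Tc$, where $a(x)^Tc=Ae$. By (V3), it is divergence-free with respect to $\nu_\infty$.

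\emph{Step 3: $w$ is linear.} Let $\varrho$ be the sub-Riemannian distance from $0$, so that $|w|\le\varrho$. Suppose that $\max_{\{\varrho=s\}}w<s$. Then for small $\delta>0$, the function $(w-(1-\delta)\varrho+\delta)_+$ is nonzero and compactly supported in $\{\varrho<s\}$. Where it is positive, its derivative along the gradient of $w$ is at least $\delta$. This contradicts Step 2. So $w$ attains the value $s$ on each sphere $\{\varrho=s\}$, and likewise the value $-s$.

Letting $s\to\infty$ yields a geodesic line through $0$ along which $w$ has slope $1$. Such a line has the form $s\mapsto(se',0)$, by \cite{Ha}. A path made of two horizontal segments shows that $\varrho(z,\tau)\le|z|+C\tau^2/|z|^3$, with $|z|$ the John norm. Hence, as $s\to\pm\infty$,
\[
|w(p)-s|\le\varrho\big((se')^{-1}p\big)\le|s|\mp\langle\pi p,e'\rangle+o(1).
\]
Therefore $w=\langle\pi,e'\rangle$. It follows that $u_\infty=A'\circ\pi$ for a constant matrix $A'$. Both $A'$ and $A'^{-1}=M^Ta(x)^{-T}$ are bounded independently of the blow-up.
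\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Restricting $\mu$ to a Borel set preserves \eqref{dens} and the tangents at almost every point of that set. So the equivalence follows from Theorem \ref{t:B} and Proposition \ref{p:lin}. A Lipschitz differentiability space with $2n$-dimensional charts satisfies (ii), by \cite[Theorem 6.6]{B15}.
\end{proof}

\section{Applications, sharpness, and open questions}

We begin with intrinsic submanifolds, where the Alberti representations can be written down.

\begin{proof}[Proof of Theorem \ref{t:C}]
Locally $S=\{f=0\}$. Let $P_x\subset\R^{2N}$ be the kernel of the horizontal differential of $f$ at $x$, which has dimension $2n$. We use the following facts from \cite{FSSC,FS,JNGV}.
\begin{itemize}
\item The measure $\mathcal H^Q\llcorner S$ is locally Ahlfors regular, and $S$ blows up at $x$ to the subgroup $P_x\times\R$.
\item Let $\mathbb V$ be an isotropic complement of $P=P_{x_0}$. Near $x_0$, $S$ is the image of a continuous graph map $w\mapsto w\cdot\phi(w)$, with $w\in P\times\R$ and $\phi(w)\in\mathbb V$. This map pushes Lebesgue measure to a measure comparable to $\mathcal H^Q\llcorner S$.
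\end{itemize}
Since $2n>N$, the subgroup $P_x\times\R$ is non-Abelian, hence a Carnot group. It is isomorphic to $\HH^n$ exactly when $P_x$ is symplectic. By Pansu's theorem \cite{Pa}, this is also exactly when it is biLipschitz to $\HH^n$. This proves necessity, and it shows that $S$ has Heisenberg tangents at its symplectic points. These form an open subset of $S$. It remains to check condition (ii) of Theorem \ref{t:A} near such a point $x_0$.

Let $e\in P\setminus\{0\}$, and let $P'$ be the symplectic complement of $P$, which has dimension $k$. The inequality $k<N$ means that $k\le2n-2$. So there is a linear embedding $\iota:P'\to P$ that reverses the symplectic form, and whose image is symplectically orthogonal to $e$. Then $\mathbb V=\{v+\iota v:v\in P'\}$ is a complement of $P$, and $\R e\oplus\mathbb V$ is isotropic.

On the cosets of the horizontal subgroup $\R e\oplus\mathbb V$, the map $f$ is $C^1$ in the Euclidean sense. By the implicit function theorem, the curves
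\[
s\mapsto w\cdot se\cdot\phi(w\cdot se)
\]
are horizontal and $C^1$. Their velocity at $x$ lies in $(e+\mathbb V)\cap P_x$, so it is close to $e$ near $x_0$. By Fubini's theorem, they form an Alberti representation of $\mathcal H^Q\llcorner S$ near $x_0$. Let $e$ run over a basis of $P$. The resulting $2n$ representations are independent with respect to the orthogonal projection onto $P$.
\end{proof}

In the lowest dimension, the tangents need not be prescribed.

\begin{corollary}
Let $X$ be a complete, geodesic, Ahlfors $4$-regular Lipschitz differentiability space with $2$-dimensional charts. If $X$ has a unique tangent at almost every point, then it is $\HH^1$-rectifiable.
\end{corollary}

\begin{proof}
By \cite{LD}, almost every tangent is a sub-Finsler Carnot group. It has homogeneous dimension $4$, so it is $\R^4$ or $\HH^1$. The Borel set where it is $\R^4$ is $4$-rectifiable, by \cite{B22}. This set is null, because a set of positive measure in a $2$-dimensional chart cannot carry four independent Alberti representations \cite{B15}. Now apply Theorem \ref{t:A}.
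\end{proof}

\begin{remark}[The lower bound in \eqref{dens} cannot be omitted]
Eriksson-Bique and Le Donne \cite{EL} study $\R^3$ with Lebesgue measure and the sub-Riemannian distance of the fields $\partial_x$ and $\partial_y+f(x)\partial_z$. Their results include the following for quasisymmetric $f$. The space is PI, a ball of radius $r$ has measure $\approx r^3|f(x+r)-f(x-r)|$, and the space depends continuously on $f$ within a uniform class.

Take $f$ singular, with $(f(x+h)-f(x))/(f(x)-f(x-h))\to1$ uniformly as $h\to0$. Such maps exist by \cite{Ca}. All blow-ups of $f$ are affine, so all tangents are $\HH^1$. The flows of the two fields give independent Alberti representations. But the $4$-density vanishes almost everywhere, so every biLipschitz image of a subset of $\HH^1$ is null.
\end{remark}

\begin{remark}[Questions]
Proposition \ref{p:lin} uses the invariance of the tangent distances. We do not know whether Theorem \ref{t:A} remains true when the tangents are only uniformly biLipschitz to $\HH^n$. Nor do we know whether it holds for any other non-Abelian Carnot group. The flux in Section \ref{s:sq} requires a single vertical direction, and the gluing in Section \ref{s:darb} requires a nondegenerate form $\omega$.
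\end{remark}

\end{document}
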